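\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pil}{\mathcal{P}_{n,m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[FPLs and critical exponents]{Fully Packed Loops with a half-turn symmetry: matchings, heights and critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The closed loops of a uniformly random Fully Packed Loop configuration (FPL) on the square grid are predicted to have the critical exponents of planar percolation. We prove this prediction for the nesting exponents at a centre of symmetry. Consider FPLs on an infinite cylinder of circumference $2n$ that are invariant under a half-turn, and let $N$ count the loops, of the FPL and of its complement, that surround one of the two centres. We show that the expectation of $(2\cos\theta)^N$ is of order $n^{2/3-6\theta^2/\pi^2}$, and that for even $n$ there is no such loop with probability $n^{-5/6+o(1)}$. These are the values given by two independent conformal loop ensembles $\mathrm{CLE}_6$; in particular $5/6$ is eight times the one-arm exponent $5/48$. The proof has three parts. An oriented FPL splits into four perfect matchings, and permuting them cyclically converts the number of nested loops into a height difference of square ice. The law of this difference is then given by the characteristic polynomial of a positive definite matrix, which makes $N$ a sum of independent two-valued variables. Finally we find the asymptotics of this polynomial up to bounded factors.
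\end{abstract}

\maketitle

\section*{Introduction}

A Fully Packed Loop configuration (FPL) selects two of the four edges at each vertex of a square grid. If the selected edges are coloured black and the others white, the grid falls apart into black loops and white loops, together with some paths if there is a boundary. FPLs are in bijection with the states of square ice and, on a square with alternating boundary conditions, with Alternating Sign Matrices.

Most of what is known about their geometry concerns the paths that end on the boundary. Razumov and Stroganov~\cite{RS} conjectured, and Cantini and Sportiello~\cite{CS} proved, that these paths pair their endpoints with the same law as the interfaces of critical bond percolation on a half-infinite cylinder. The FPLs in a triangle studied by Fischer and Nadeau~\cite{FN} are a tool for counting such pairings. This leaves open whether FPLs also resemble percolation in the interior, where the closed loops are.

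In the physics literature the answer has been expected for a long time. The Coulomb gas analysis of Jacobsen and Kondev~\cite{JK,JK2} indicates that on large scales the loops of each colour behave like percolation interfaces, the two colours being independent. The model was solved by the Bethe ansatz in~\cite{DN,JZ}, and exponents were derived from this solution, non-rigorously, in~\cite{DN2}.

On the rigorous side, the \emph{height function} of square ice is now well understood. Its variance is logarithmic~\cite{DHLRR}, and convergence to the Gaussian free field, proven in~\cite{DKLM} for a range of six-vertex weights, is extended to square ice in the preprint~\cite{OAI}. But the loops of an FPL are not level lines of this function, and no positive association is known for them. Even on the honeycomb lattice, where FPLs are complements of dimer covers, the theorem of Glazman and Rey~\cite{GR} is a qualitative alternative between infinitely many nested loops and an infinite path. To our knowledge, no critical exponent of the closed loops of an FPL has been established.

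The present article determines a continuous family of such exponents. We consider uniform FPLs on an infinite cylinder of circumference $2n$ that are invariant under a half-turn. The half-turn fixes two faces, and $N$ denotes the number of loops, black or white, that surround one of them. Theorem~\ref{theo:main} states that
\[
\E_n\bigl[(2\cos\theta)^N\bigr]=n^{\frac23-\frac{6\theta^2}{\pi^2}}\,e^{O(1)}\quad\text{for }|\Re\theta|<\frac\pi2,
\qquad
\Prob_n[N=0]=n^{-\frac56+o(1)}\quad\text{for even }n.
\]
This agrees with the percolation prediction for every loop weight $2\cos\theta\ge0$, the last case being that of the one-arm exponent $5/48$; see Remark~\ref{rem:percolation}. The half-turn is essential to our method, and so is counting both colours together. We do not prove the existence of a scaling limit, nor the corresponding statement around a face that is not a centre of symmetry.
\medskip

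There are three contributions:
\begin{enumerate}
\item an exact identity that exchanges the number of nested loops with a height difference (Theorem~\ref{theo:exchange} and Corollary~\ref{cor:loops_heights});
\item a determinant formula for the law of $N$ at every size (Theorem~\ref{theo:product});
\item the asymptotics of this determinant, which gives the exponents and a central limit theorem (Theorem~\ref{theo:main} and Corollary~\ref{cor:clt}).
\end{enumerate}
The definitions and the main statement are in Section~\ref{sec:def}. The rest of the article follows this list, as we now explain.

\subsection*{Loops, matchings and heights}

Section~\ref{sec:exchange} starts from two devices used in~\cite[Sections 2 and 3]{FN}. Loops are oriented and weighted by their turns, an idea that goes back to~\cite{BKW}, and an oriented FPL is split into two perfect matchings. Treating both colours in this way gives four matchings; this is the four-colouring model of~\cite{KH,JK}. The total turning does not change when the four matchings are permuted cyclically, which may be seen as a trace of the $U_q(\widehat{\mathfrak{sl}}_4)$ symmetry found in~\cite{JZ}. This permutation destroys the loops. We show that nevertheless, on a sphere with four cone points of angle $\pi$, it converts the nesting at two of these points into the height difference between them. We have not seen this consequence before.

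\subsection*{A determinant for the heights}

In Section~\ref{sec:det} we fold the Bethe vector of square ice in two. The result factorizes, much as Kuperberg's partition function for half-turn symmetric Alternating Sign Matrices does~\cite{Kup}. By the Bethe equations, the factor that matters is the characteristic polynomial of a positive definite Lax matrix of Ruijsenaars~\cite{Rui}. It plays the role that the Pascal matrix has in the conjectures of Mitra and Nienhuis on percolation loops~\cite{MN}.

\subsection*{Critical exponents}

Section~\ref{sec:estimates} proves two estimates for a ratio of two values of this polynomial. One is an upper bound in a whole strip, and comes from Ruijsenaars' duality. The other shows that the bound is attained, up to a constant, at a single point. In Section~\ref{sec:exponents}, Harnack's inequality spreads this information over the strip, and the exponents follow.

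%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definitions}
\label{sec:def}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We draw the square grid with vertex set $(\Z+\frac12)^2$, so that its faces are centred at the integer points. The vertex $(j+\frac12,k+\frac12)$ is \emph{even} or \emph{odd} according to the parity of $j+k$. Throughout, $n,m\ge2$ are integers.

\subsection{FPLs on a pillow}

\begin{defi}[The pillow $\Pil$]
The \emph{pillow} $\Pil$ is the quotient of the torus $\R^2/(2n\Z\times2m\Z)$ by the half-turn $z\mapsto-z$, together with the image of the grid. Its \emph{corners} are the fixed points
\[
x=(0,0),\qquad y=(n,0),\qquad x'=(0,m),\qquad y'=(n,m).
\]
\end{defi}

The pillow is an oriented sphere, flat except at the corners, where the total angle is $\pi$. The half-turn preserves the parity of vertices, so the graph on $\Pil$ is bipartite and $4$-regular.

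\begin{defi}
An \emph{FPL} on $\Pil$ is a colouring $f$ of the edges in black and white with two edges of each colour at each vertex. Its \emph{loops} are its monochromatic cycles, and $\ell(f)$ is their number. We let $N(f)$ (\emph{resp.} $N'(f)$) be the number of loops that separate $x$ from $y$ (\emph{resp.} $x'$ from $y'$).
\end{defi}

These FPLs are the half-turn symmetric FPLs of the torus. The segment $[x,y]$ crosses $n$ edges, and a loop separates $x$ from $y$ if and only if it uses an odd number of them. Hence $N\le n$ and $N\equiv n\pmod 2$.

Put an arrow on each black edge from its even to its odd end, and on each white edge from its odd to its even end. This is the usual bijection with \emph{ice configurations}, in which two arrows enter each vertex. For $0\le j\le m$ we record the arrows through the points $(k-\frac12,j)$, $1\le k\le 2n$, in a word of length $2n$, writing $0$ for up and $1$ for down. Given a word $u$, let $u^*$ be obtained by reversing it and exchanging $0$ and $1$. Then FPLs on $\Pil$ correspond to ice configurations on a cylinder with $m$ rows of $2n$ vertices, whose bottom and top words have the form $uu^*$ and $vv^*$ respectively. We set
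\[
h(f)=|u|_0-|u|_1,\qquad h'(f)=|v|_0-|v|_1,
\]
where $|u|_0$ and $|u|_1$ count the letters of $u$. Thus $h$ is the difference between the ice heights at $x$ and $y$.

\subsection{The infinite cylinder}

Let $V$ be the transfer matrix of square ice, indexed by the words with $n$ letters of each kind. It is symmetric and irreducible, with nonnegative entries and positive diagonal~\cite{Lieb}. Let $\Omega$ be its Perron--Frobenius vector.

Choose an FPL on $\Pil$ uniformly and let $m\to\infty$. By the Perron--Frobenius theorem, any fixed number of bottom rows converges in law and becomes independent of the top word. We denote the limit law by $\Prob_n$ and its expectation by $\E_n$. Under $\Prob_n$ the bottom word is $uu^*$ with probability proportional to $\Omega(uu^*)$. The rows are then added one by one, each admissible row having probability proportional to the entry of $\Omega$ at its upper word.

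\begin{lem}
\label{lem:limit}
Under $\Prob_n$ all loops are almost surely finite. As $m\to\infty$, the pair $(N,h')$ on $\Pil$ converges in law to two independent variables, distributed as $N$ and $h$ under $\Prob_n$.
\end{lem}

\begin{proof}
Let $v=0101\cdots01$ and $\bar v=1010\cdots10$. In a row between $v$ and $\bar v$, the horizontal edges form a loop around the cylinder. In a row between two equal words, each column changes colour. So four consecutive words $v,\bar v,\bar v,v$ produce a black loop and a white loop around the cylinder. By irreducibility this pattern occurs infinitely often under $\Prob_n$. Since loops of the same colour are disjoint, all loops are finite. Moreover $N$ is determined by the rows up to the first occurrence of the pattern, both under $\Prob_n$ and on $\Pil$. The second claim follows.
\end{proof}

After unfolding, $\Prob_n$ is the uniform law on half-turn symmetric FPLs of the cylinder $(\R/2n\Z)\times\R$, and $N$ is the number of contractible loops that surround $x$ or $y$. Indeed, such a loop and its image under the half-turn have the same colour and enclose the same area around the same point, so they coincide.

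\subsection{The nesting exponents}

We can now state the main result.

\begin{theo}
\label{theo:main}
\leavevmode
\begin{enumerate}
\item\label{it:main1} In the strip $|\Re\theta|<\pi/2$ we have
\[
\E_n\bigl[(2\cos\theta)^N\bigr]=n^{\frac23-\frac{6\theta^2}{\pi^2}}\,e^{\varepsilon_n(\theta)},
\]
where the functions $\varepsilon_n$ are holomorphic, and bounded on compact sets uniformly in $n$.
\item\label{it:main2} As $n\to\infty$ through even integers, $\Prob_n[N=0]=n^{-5/6+o(1)}$.
\end{enumerate}
\end{theo}

Every positive weight is of the form $2\cos\theta$ with $\theta$ real or purely imaginary in this strip.

\begin{cor}
\label{cor:clt}
We have
\[
\E_n[N]=\frac{4}{\sqrt3\,\pi}\log n+O(1),\qquad
\operatorname{Var}_n[N]=\Bigl(\frac{16}{3\sqrt3\,\pi}-\frac4{\pi^2}\Bigr)\log n+O(1),
\]
and $N$ is asymptotically normal. The expected number of black loops around $x$ is $\frac1{\sqrt3\,\pi}\log n+O(1)$.
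\end{cor}

Both statements are proven in Section~\ref{sec:exponents}.

\begin{rem}
\label{rem:percolation}
Here is the comparison with percolation, which is not used in the proofs. Give a weight $2\cos\theta$ to each loop of a nested $\mathrm{CLE}_6$ that surrounds the origin and has conformal radius between $1$ and $R$. By the law of these radii~\cite{SSW}, the expected weight behaves like $R^{-\xi(\theta)}$ with
\[
\xi(\theta)=\frac{3\theta^2}{4\pi^2}-\frac1{12},
\]
and $\xi(\pi/2)=5/48$ is the one-arm exponent~\cite{LSW}. The conformal coordinate at a corner of the pillow is $z^2$, so that $R$ is of order $n^2$. With two corners and two independent colours, the prediction is $n^{-8\xi(\theta)}$. This is the order given by Theorem~\ref{theo:main}.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Recovering the loops from the heights}
\label{sec:exchange}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

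This section is purely combinatorial. Its outcome is that the law of $h$ determines the law of $N$.

\subsection{Oriented FPLs and four matchings}

An \emph{oriented FPL} is an FPL on $\Pil$ with a direction chosen on each loop. These directions have nothing to do with the ice arrows. We sort the edges into four classes:
\begin{center}
\begin{tabular}{c|cc}
 & from even to odd & from odd to even\\ \hline
black & $M_1$ & $M_2$\\
white & $M_3$ & $M_4$
\end{tabular}
\end{center}
Each vertex meets each class once. Conversely, any ordered partition of the edges into four perfect matchings comes from a unique oriented FPL. Therefore
\[
\varrho:(M_1,M_2,M_3,M_4)\longmapsto(M_4,M_1,M_2,M_3)
\]
is a permutation of the set of oriented FPLs. Let $t(f)$ be the number of left turns minus the number of right turns, summed over all loops of $f$.

\begin{lem}
\label{lem:turns}
For every oriented FPL $f$ we have $t(\varrho f)=t(f)$.
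\end{lem}

\begin{proof}
Fix a vertex and name its edges $1,2,3,4$ after their classes. Let $t_{jk}$ be $1$, $0$ or $-1$ according as a path that enters by $j$ and leaves by $k$ turns left, goes straight or turns right. Then $t_{kj}=-t_{jk}$. An odd vertex contributes $t_{12}+t_{34}$ to $t(f)$ and $t_{41}+t_{23}$ to $t(\varrho f)$. At an even vertex both contributions change sign.

If $1$ is opposite to $3$, the edges are in cyclic order and $t_{12}=t_{23}=t_{34}=t_{41}$. If $1$ is opposite to $2$, then $t_{12}=t_{34}=0$ and $t_{41}=t_{32}=-t_{23}$. If $1$ is opposite to $4$, then $t_{41}=t_{23}=0$ and $t_{12}=t_{43}=-t_{34}$. In each case the two contributions agree.
\end{proof}

\subsection{Exchanging loops and heights}

For a directed loop and a corner $p$, let $\chi_p$ be $1$ if $p$ lies in the disc to the left of the loop, and $0$ otherwise. For an oriented FPL $f$ we define
\[
k(f)=\sum_{\text{all loops}}(1-\chi_x-\chi_y),\qquad
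d(f)=\sum_{\text{black loops}}(\chi_x-\chi_y)-\sum_{\text{white loops}}(\chi_x-\chi_y).
\]
We define $k'(f)$ and $d'(f)$ in the same way from $x'$ and $y'$.

\begin{prop}
\label{prop:statistics}
For every oriented FPL $f$,
\[
k'(\varrho f)=k(f),\qquad h(\varrho f)=d(f),\qquad d'(\varrho f)=-h'(f).
\]
\end{prop}

\begin{proof}
Let $[p,q]$ be one of the directed segments $[x,y]$, $[x',y']$, $[x,x']$, $[y,y']$. Let $\Phi_j$ count the edges of $M_j$ that cross it, with sign $+$ if the even end is on the right of the segment and sign $-$ otherwise. A directed loop crosses the segment from right to left $\chi_p-\chi_q$ times more often than from left to right. Hence
\begin{equation}
\label{eq:flux}
\sum_{\text{black loops}}(\chi_p-\chi_q)=\Phi_1-\Phi_2,\qquad
\sum_{\text{white loops}}(\chi_p-\chi_q)=\Phi_3-\Phi_4 .
\end{equation}
On $[x,y]$ this gives $d=\Phi_1-\Phi_2-\Phi_3+\Phi_4$, while $h=\Phi_1+\Phi_2-\Phi_3-\Phi_4$ by the definition of the ice arrows. The same formulas on $[x',y']$ give $d'$ and $h'$. Since $\varrho$ replaces $(\Phi_1,\Phi_2,\Phi_3,\Phi_4)$ by $(\Phi_4,\Phi_1,\Phi_2,\Phi_3)$, the last two identities follow.

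Next, by~\eqref{eq:flux}, $k'-k$ is the sum of the values of $\Phi_1-\Phi_2+\Phi_3-\Phi_4$ on $[x,x']$ and on $[y,y']$. So $k'-k$ changes sign under $\varrho$. On the other hand, each corner carries curvature $\pi$. By the Gauss--Bonnet formula, the left turns of a loop exceed its right turns by $4-2(\chi_x+\chi_y+\chi_{x'}+\chi_{y'})$. Thus $k+k'=t/2$, which is invariant by Lemma~\ref{lem:turns}. This proves the first identity.
\end{proof}

\begin{theo}
\label{theo:exchange}
For all $n,m$ and all $\gamma\in\mathbb{C}$, the sum
\[
G(\theta,\theta')=\sum_{f}(2\cos\gamma)^{\ell(f)-N(f)}\,(2\cos\theta)^{N(f)}\,e^{i\theta'h'(f)}
\]
over the FPLs on $\Pil$ is symmetric in $\theta$ and $\theta'$.
\end{theo}

\begin{proof}
A loop that separates $x$ from $y$ contributes $0$ to $k$ and $\pm1$ to $d$. Any other loop contributes $\pm1$ to $k$ and $0$ to $d$. In both cases the sign changes when the loop is reversed. Therefore
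\[
G(\theta,\theta')=\sum_{f\text{ oriented}}e^{i(\gamma k+\theta d+\theta'h')}
=\sum_{f\text{ oriented}}e^{i(\gamma k'+\theta h-\theta'd')},
\]
where the second equality is Proposition~\ref{prop:statistics}. Summing over the directions again, the last expression becomes
\[
\sum_f(2\cos\gamma)^{\ell(f)-N'(f)}(2\cos\theta')^{N'(f)}e^{i\theta h(f)} .
\]
Translating the ice configuration by $(0,m)$ preserves $\ell$ and exchanges $(N,h)$ with $(N',h')$. So this sum is $G(\theta',\theta)$.
\end{proof}

\begin{cor}
\label{cor:loops_heights}
For all $\theta\in\mathbb{C}$,
\[
\E_n\bigl[(2\cos\theta)^N\bigr]=\frac{\E_n[e^{i\theta h}]}{\E_n[e^{i\pi h/3}]} .
\]
\end{cor}

\begin{proof}
Take $\gamma=\theta'=\pi/3$ in Theorem~\ref{theo:exchange}, divide by the number of FPLs, and let $m\to\infty$. Lemma~\ref{lem:limit} gives $\E_n[(2\cos\theta)^N]\,\E_n[e^{i\pi h/3}]=\E_n[e^{i\theta h}]$. The case $\theta=0$ shows that the second factor is not zero.
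\end{proof}

\begin{rem}
The case $n=2$ can be checked by hand. Here $\omega=\Omega(0101)/\Omega(0011)$ equals $(\sqrt{33}-1)/4$, and the corollary gives $\Prob_2[N=0]=(2\omega-2)/(2\omega-1)$. Directly, $N=0$ requires an alternating bottom word and one of two equally likely pairings of its four edges, which has probability $\omega/(2\omega+2)$. The two values agree because $2\omega^2+\omega=4$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A determinant for the heights}
\label{sec:det}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now compute $\E_n[e^{i\theta h}]$. For $0<\kappa\le\pi/2$ and real $t$, let $\varphi_\kappa(t)=2\arctan(\cot\kappa\,\tanh t)$. This odd function satisfies
\begin{equation}
\label{eq:phi}
e^{i\varphi_\kappa(t)}=-\frac{\sinh(t-i\kappa)}{\sinh(t+i\kappa)},\qquad
\varphi_\kappa'(t)=\frac{\sin2\kappa}{\sinh^2t+\sin^2\kappa},\qquad
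\varphi_\kappa(+\infty)=\pi-2\kappa .
\end{equation}

\subsection{The Bethe vector}

Let $0<\eta\le\pi/2$. A vertex of an ice configuration gets weight $a(\lambda)=\cosh(\lambda+i\eta/2)$ if all its arrows point up or right, or all point down or left. It gets weight $b(\lambda)=\cosh(\lambda-i\eta/2)$ if all point up or left, or all point down or right. The two remaining types get weight $\sin\eta$. At $\lambda=0$ the weights are positive and define a symmetric transfer matrix $V_\eta$; the matrix $V_{\pi/3}$ is a multiple of $V$. For real $\lambda$ we have $a(\lambda)/b(\lambda)=e^{ip(\lambda)}$, where $p=\varphi_{(\pi-\eta)/2}$. We also put
\[
r(t)=\frac{\sinh(t+i\eta)}{\sinh t},\qquad J(t)=\log|r(t)|=\frac12\log\Bigl(1+\frac{\sin^2\eta}{\sinh^2t}\Bigr).
\]

Let $\langle v|B(\lambda)|u\rangle$ be the weight of a non-periodic row with lower word $u$ and upper word $v$, whose two external horizontal arrows point outwards. It vanishes unless $|v|_1=|u|_1+1$. Given distinct reals $\lambda_1,\dots,\lambda_n$, we write $\lambda_{jk}=\lambda_j-\lambda_k$ and $[n]=\{1,\dots,n\}$. We use three standard facts from the algebraic Bethe ansatz~\cite{KBI}; the second is due to Izergin and Korepin~\cite{IK}.
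\begin{enumerate}
\item[(B1)] The matrices $B(\lambda)$ of a given width commute. For $S\subseteq[n]$ we can thus set $B_S=\prod_{j\in S}B(\lambda_j)$.
\item[(B2)] If the rows are cut into a left part of width $n_1$ and a right part of width $n_2$, then
\[
B_{[n]}|0^{n_1+n_2}\rangle=\sum_{S\subseteq[n]}\;\prod_{j\in S}a(\lambda_j)^{n_2}\prod_{k\notin S}b(\lambda_k)^{n_1}\prod_{j\in S,\,k\notin S}r(\lambda_{kj})\;\,B_S|0^{n_1}\rangle\otimes B_{S^c}|0^{n_2}\rangle .
\]
\item[(B3)] If $e^{2inp(\lambda_j)}=\prod_{k\ne j}r(\lambda_{jk})/r(\lambda_{kj})$ for all $j$, then $\Psi=B_{[n]}|0^{2n}\rangle$ is zero or an eigenvector of $V_\eta$.
\end{enumerate}
By~\eqref{eq:phi}, the hypothesis of (B3) follows from the \emph{Bethe equations}
\begin{equation}
\label{eq:bethe}
2n\,p(\lambda_j)+\sum_{k=1}^n\varphi_\eta(\lambda_{jk})=\pi(2j-n-1),\qquad 1\le j\le n .
\end{equation}
The next lemma, and the continuation in $\eta$ that we use after it, go back to Yang and Yang~\cite{YY}; see also~\cite{DKKMT}.

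\begin{lem}
\label{lem:roots}
The system~\eqref{eq:bethe} has a unique real solution. It is analytic in $\eta$ and satisfies $\lambda_1<\dots<\lambda_n$ and $\lambda_{n+1-j}=-\lambda_j$.
\end{lem}

\begin{proof}
The solutions are the critical points of
\[
2n\sum_j\int_0^{\lambda_j}p+\sum_{j<k}\Bigl(\int_0^{\lambda_{kj}}\varphi_\eta-\pi\lambda_{kj}\Bigr).
\]
This function has a positive definite Hessian. Up to a bounded term it is at least $2n\eta\sum_j|\lambda_j|-2\eta\sum_{j<k}|\lambda_{kj}|\ge2\eta\sum_j|\lambda_j|$. So it has exactly one critical point, which is analytic in $\eta$ by the implicit function theorem. Uniqueness gives the symmetry. The $\lambda_j$ increase because $2np(t)+\sum_k\varphi_\eta(t-\lambda_k)$ is an increasing function of $t$.
\end{proof}

From now on the $\lambda_j$ denote this solution. For $j\ne k$ we have
\begin{equation}
\label{eq:beta}
r(\lambda_{kj})=e^{J(\lambda_{jk})+i\beta_{jk}},\qquad\text{where}\quad \beta_{jk}=\tfrac12\varphi_\eta(\lambda_{jk})+\tfrac\pi2\sgn(k-j)=-\beta_{kj},
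\end{equation}
and the Bethe equations take the form
\begin{equation}
\label{eq:bethe_beta}
n\,p(\lambda_j)+\sum_{k\ne j}\beta_{jk}=0 .
\end{equation}

\subsection{Folding the Bethe vector}

Define
\[
W(S)=\prod_{j\in S,\,k\notin S}e^{J(\lambda_{jk})},\qquad
g(\theta)=\sum_{S\subseteq[n]}W(S)\,e^{i\theta(n-2|S|)} .
\]
Since $W(S)=W(S^c)$, the function $g$ is even, and it is real on the real axis.

\begin{prop}
\label{prop:fold}
For $\eta=\pi/3$ we have $\E_n[e^{i\theta h}]=g(\theta)/g(0)$.
\end{prop}

\begin{proof}
Let $\eta$ be arbitrary at first, and apply (B2) with $n_1=n_2=n$. After division by $\prod_kb(\lambda_k)^n$, the coefficient of the term indexed by $S$ has modulus $W(S)$ and argument
\[
\sum_{j\in S}\Bigl(np(\lambda_j)+\sum_{k\notin S}\beta_{jk}\Bigr).
\]
This argument is zero, by~\eqref{eq:bethe_beta} and the antisymmetry of $\beta$.

A half-turn preserves the vertex weights and keeps outward arrows outward. Hence $\langle u^*|B_{S^c}|0^n\rangle=\langle1^n|B_{S^c}|u\rangle$ for every word $u$ of length $n$, and
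\[
\sum_u\langle u|B_S|0^n\rangle\,\langle u^*|B_{S^c}|0^n\rangle=\langle1^n|B_{[n]}|0^n\rangle
\]
does not depend on $S$. Only words with $|u|_1=|S|$ contribute to this sum. We obtain
\begin{equation}
\label{eq:fold}
\sum_ue^{i\theta(|u|_0-|u|_1)}\,\Psi(uu^*)=\langle1^n|B_{[n]}|0^n\rangle\prod_kb(\lambda_k)^n\cdot g(\theta).
\end{equation}

It remains to replace $\Psi$ by the normalized Perron--Frobenius vector $\Omega_\eta$ of $V_\eta$, which is analytic in $\eta$. At $\eta=\pi/2$ the function $r$ is odd and $p(\lambda_j)=\pi(2j-n-1)/(2n)$. Iterating (B2), the entry of $\Psi$ at the word with $1$s in positions $q_1<\dots<q_n$ is then a nonzero constant times $\det(e^{-ip(\lambda_j)q_k})$. This is a nonzero constant times
\[
\prod_{j<k}\sin\frac{\pi(q_k-q_j)}{2n}>0 .
\]
So for $\eta$ close to $\pi/2$ the eigenvector $\Psi$ is not orthogonal to $\Omega_\eta$, and is therefore a multiple of it. By analyticity, $\Psi$ is a multiple of $\Omega_\eta$ for all $\eta$, and a nonzero one outside a discrete set. Outside that set~\eqref{eq:fold} gives
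\[
\frac{\sum_ue^{i\theta(|u|_0-|u|_1)}\,\Omega_\eta(uu^*)}{\sum_u\Omega_\eta(uu^*)}=\frac{g(\theta)}{g(0)} .
\]
Both sides are continuous in $\eta$, so the equality also holds at $\eta=\pi/3$.
\end{proof}

\subsection{The Lax matrix}

In the rest of the article $\eta=\pi/3$. For real $t_j$, Cauchy's determinant reads
\begin{equation}
\label{eq:cauchy}
\det_{j,k}\Bigl(\frac{\sinh i\eta}{\sinh(t_j-t_k+i\eta)}\Bigr)=\prod_{j<k}\frac{\sinh^2(t_j-t_k)}{\sinh^2(t_j-t_k)+\sin^2\eta}=\prod_{j<k}e^{-2J(t_j-t_k)} .
\end{equation}
Following~\cite{Rui}, let $w_j=\prod_{k\ne j}e^{J(\lambda_{jk})}$ and consider the Hermitian matrix
\[
L_{jk}=\sqrt{w_jw_k}\;\frac{\sinh i\eta}{\sinh(\lambda_{jk}+i\eta)},\qquad 1\le j,k\le n .
\]
By~\eqref{eq:cauchy} its principal minors are the numbers $W(S)$. So $L$ is positive definite with determinant $1$. Write its eigenvalues as $e^{2\sigma_1},\dots,e^{2\sigma_n}$ with $\sigma_j$ real. Then
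\begin{equation}
\label{eq:g_product}
g(\theta)=e^{in\theta}\det(1+e^{-2i\theta}L)=\prod_{j=1}^n2\cos(\theta+i\sigma_j).
\end{equation}
As $g$ is even, the $\sigma_j$ are placed symmetrically around $0$. The next lemma is an instance of the self-duality of~\cite{Rui}.

\begin{lem}
\label{lem:dual}
The $\sigma_j$ are distinct, and the numbers $\widehat w_j=\prod_{k\ne j}e^{J(\sigma_j-\sigma_k)}$ satisfy
\[
\sum_j\widehat w_j\le\sum_j\cosh2\lambda_j .
\]
\end{lem}

\begin{proof}
Let $X$ be the diagonal matrix with entries $e^{2\lambda_j}$, and $\zeta$ the column vector with entries $e^{\lambda_j}\sqrt{w_j}$. By the definition of $L$,
\[
e^{i\eta}XL-e^{-i\eta}LX=2\sinh(i\eta)\,\zeta\zeta^\dagger .
\]
Let $\widehat X$ be the matrix of $X$ in an orthonormal basis of eigenvectors of $L$. In this basis the relation says that
\[
\widehat X_{jk}=\zeta'_j\,\overline{\zeta'_k}\;\frac{\sinh i\eta}{\sinh(\sigma_k-\sigma_j+i\eta)}
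\]
for certain numbers $\zeta'_j$. Since $\widehat X$ is invertible, \eqref{eq:cauchy} shows that the $\sigma_j$ are distinct and the $\zeta'_j$ nonzero. We have $\widehat X_{jj}=|\zeta'_j|^2$, while Cramer's rule and~\eqref{eq:cauchy} give $(\widehat X^{-1})_{jj}=\widehat w_j^{\,2}/|\zeta'_j|^2$. Hence $2\widehat w_j\le\widehat X_{jj}+(\widehat X^{-1})_{jj}$. Now sum over $j$.
\end{proof}

Let $s_1<\dots<s_\nu$ be the positive numbers among the $\sigma_j$, so that $\nu=\lfloor n/2\rfloor$.

\begin{theo}
\label{theo:product}
For all $w\in\mathbb{C}$, written as $w=2\cos\theta$,
\[
\E_n[w^N]=\frac{g(\theta)}{g(\pi/3)}=w^{n-2\nu}\prod_{j=1}^{\nu}\frac{w^2+4\sinh^2s_j}{1+4\sinh^2s_j} .
\]
In particular, $\lfloor N/2\rfloor$ is distributed as a sum of $\nu$ independent Bernoulli variables.
\end{theo}

\begin{proof}
The first equality combines Corollary~\ref{cor:loops_heights} and Proposition~\ref{prop:fold}. The second follows from~\eqref{eq:g_product}, because $\cos(\theta+is)\cos(\theta-is)=\cos^2\theta+\sinh^2s$.
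\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two estimates for the determinant}
\label{sec:estimates}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we study the ratio
\[
F(\theta)=n^{-4\theta/\pi}\,\frac{g(\theta-\pi/6)}{g(\theta+\pi/6)} .
\]
The letters $c,C$ denote positive constants that do not depend on $n$ and may change from line to line. We may assume that $n$ is large.

\subsection{Location of the Bethe roots}

For $\eta=\pi/3$ the functions $p$ and $\varphi_\eta$ coincide, and we call them $\varphi$. Put $\Lambda=\lambda_n$ and
\[
H(t)=\pi\sum_k\sgn(t-\lambda_k),\qquad Z_\infty(t)=2n\arctan\sinh\tfrac{3t}2=\pi n-4n\arctan e^{-3t/2} .
\]
The following is a simple form of the condensation of Bethe roots, cf.~\cite{DKKMT}.

\begin{lem}
\label{lem:location}
We have $|H-Z_\infty|\le3\pi/2$ on $\R$. Moreover
\[
\Lambda=\tfrac23\log n+O(1)\qquad\text{and}\qquad\sum_j\widehat w_j\le Cn^{4/3}.
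\]
\end{lem}

\begin{proof}
The function $Z(t)=2n\varphi(t)+\sum_k\varphi(t-\lambda_k)$ increases from $-\pi n$ to $\pi n$, and $Z(\lambda_j)=\pi(2j-n-1)$. Hence $|Z-H|\le\pi$. Let $K$ be the operator of convolution with $\varphi'/(2\pi)$. It has norm $1/3$ on bounded functions, and $Z=2n\varphi+KH$.

The Fourier transforms of $\varphi'$ and $Z_\infty'$ at frequency $s$ are
\[
\frac{2\pi}{1+2\cosh(\pi s/3)}\qquad\text{and}\qquad\frac{2\pi n}{\cosh(\pi s/3)} .
\]
As $\varphi$ and $Z_\infty$ are odd, this gives $Z_\infty=2n\varphi+KZ_\infty$. So $Z-Z_\infty=K(Z-Z_\infty)+K(H-Z)$, and therefore $|Z-Z_\infty|\le\pi/2$. This proves the first claim.

At $t=\lambda_{n+1-k}$ the last inequality becomes
\[
\bigl|4n\arctan e^{-3\lambda_{n+1-k}/2}-\pi(2k-1)\bigr|\le\pi/2 .
\]
For $k=1$ it gives the estimate for $\Lambda$, and for all $k$ it gives $e^{2\lambda_{n+1-k}}\le C(n/k)^{4/3}$. Thus $\sum_j\cosh2\lambda_j=\sum_je^{2\lambda_j}\le Cn^{4/3}$, and we conclude by Lemma~\ref{lem:dual}.
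\end{proof}

\subsection{An upper bound in a strip}

\begin{prop}
\label{prop:upper}
For each $\delta>0$ there is a constant $C_\delta$ such that $|F(\theta)|\le C_\delta$ whenever $0\le\Re\theta\le\pi/3-\delta$.
\end{prop}

\begin{proof}
Let $\theta_j=\pi/3-i\sigma_j$. By~\eqref{eq:g_product} we have the partial fraction expansion
\[
\frac{g(\theta-\pi/6)}{g(\theta+\pi/6)}=\cos\frac{n\pi}3+\sum_j\rho_j\cot(\theta-\theta_j),\qquad |\rho_j|=\widehat w_j\sin\frac\pi3 .
\]
Lemma~\ref{lem:location} gives $\sum_j|\rho_j|\le Cn^{4/3}$. Consequently $|F|\le C$ on the line $\Re\theta=\pi/2$, and the residues $\rho'_j=n^{-4\theta_j/\pi}\rho_j$ of $F$ satisfy $\sum_j|\rho'_j|\le C$. On the line $\Re\theta=0$ we have $|F|=1$, since $g$ is even and real.

The function $F(\theta)-\sum_j\rho'_j\cot(\theta-\theta_j)$ is holomorphic and bounded in the strip $0\le\Re\theta\le\pi/2$. Its modulus is at most $C$ on both boundary lines, and hence in the whole strip. Finally, the cotangents are bounded in terms of $\delta$ for $0\le\Re\theta\le\pi/3-\delta$.
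\end{proof}

\subsection{The value at one point}

\begin{prop}
\label{prop:point}
We have $c\le F(\pi/12)\le C$. Equivalently,
\[
\log\frac{g(\pi/4)}{g(\pi/12)}=-\frac13\log n+O(1).
\]
\end{prop}

For the proof we fix $\theta=\pi/12$ and introduce
\[
Q(t)=\sum_{S\subseteq[n]}W(S)\,e^{i\theta(n-2|S|)}\prod_{j\in S}\sinh\bigl(t-\lambda_j+\tfrac{i\pi}6\bigr)\prod_{k\notin S}\sinh\bigl(t-\lambda_k-\tfrac{i\pi}6\bigr).
\]
Exchanging $S$ and $S^c$ shows that $Q$ is real on $\R$. Since $\sum_j\lambda_j=0$, we have
\[
Q(t)\sim(\pm\tfrac12)^ne^{\pm nt}g(\theta\mp\pi/6)\qquad\text{as }t\to\pm\infty,
\]
and both values of $g$ are positive by~\eqref{eq:g_product}. So $Q$ is a constant multiple of $\prod_{k=1}^n\sinh(t-z_k)$ for certain $z_k$, defined modulo $i\pi$, and
\begin{equation}
\label{eq:sum_zeros}
\exp\Bigl(2\sum_kz_k\Bigr)=\frac{g(\pi/4)}{g(\pi/12)} .
\end{equation}

\begin{lem}
\label{lem:zeros}
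The function $Q$ has no zero with $\pi/6\le\Im t\le5\pi/6$.
\end{lem}

\begin{proof}
Let $D_\pm$ be the diagonal matrices with entries $\sinh(t-\lambda_j\pm i\pi/6)$. Expanding in principal minors of $L$, we find $Q(t)=e^{in\theta}\det(D_-+e^{-2i\theta}LD_+)$.

Suppose $Q(t)=0$, so that $D_-v=-e^{-2i\theta}LD_+v$ for some $v\ne0$. The kernels of $D_+$ and $D_-$ meet trivially, so $D_+v\ne0$. As $L$ is positive definite and $\cos2\theta>0$, the number $(D_+v)^\dagger D_-v$ has negative real part. But the $j$th diagonal entry of $D_+^\dagger D_-$ has real part
\[
\tfrac12\Bigl(\tfrac12\cosh\bigl(2\Re t-2\lambda_j\bigr)-\cos(2\Im t)\Bigr),
\]
which is nonnegative in the given range. This is a contradiction.
\end{proof}

We can therefore choose the $z_k$ with $|\Im z_k|<\pi/6$, and they then form a multiset closed under conjugation. Put $\alpha_k=\Re z_k$ and $\kappa_k=\pi/6+\Im z_k\in(0,\pi/3)$. Conjugation replaces $\kappa_k$ by $\pi/3-\kappa_k$. Define
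\begin{equation}
\label{eq:Y}
Y(t)=n\varphi(t)+\sum_{k=1}^n\varphi_{\kappa_k}(t-\alpha_k)-2\theta .
\end{equation}
By~\eqref{eq:phi}, $Y$ increases strictly from $-\pi n-2\theta$ to $\pi n-2\theta$.

\begin{lem}
\label{lem:phase}
For all $j$ we have $Y(\lambda_j)=\pi(2j-n-1)$. In particular $|Y-H|\le\pi$ on $\R$.
\end{lem}

\begin{proof}
At $t=\lambda_j+i\pi/6$ only the sets $S$ that contain $j$ contribute to $Q(t)$. Write $S'=S\setminus\{j\}$ and $S''=S^c$. By~\eqref{eq:beta}, $\sinh(\lambda_{jk}+i\eta)=e^{J(\lambda_{jk})-i\beta_{jk}}\sinh\lambda_{jk}$. Together with~\eqref{eq:bethe_beta} this gives
\[
Q\bigl(\lambda_j+\tfrac{i\pi}6\bigr)=i\,e^{-i\theta+in\varphi(\lambda_j)/2}\;\Xi\;w_j\sin\eta\prod_{k\ne j}\sinh\lambda_{jk},
\]
where
\[
\Xi=\sum_{S'\sqcup S''=[n]\setminus\{j\}}\;\prod_{k\in S',\,l\in S''}e^{J(\lambda_{kl})}\prod_{k\in S'}e^{-i(\theta+\beta_{jk}/2)}\prod_{l\in S''}e^{i(\theta+\beta_{jl}/2)} .
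\]
Exchanging $S'$ and $S''$ shows that $\Xi$ is real, and $\Xi\ne0$ by Lemma~\ref{lem:zeros}. Since $Q$ is real on $\R$, we get
\[
\frac{Q(\lambda_j-i\pi/6)}{Q(\lambda_j+i\pi/6)}=-e^{2i\theta-in\varphi(\lambda_j)} .
\]
Pairing the zero $z_k$ in the numerator with $\bar z_k$ in the denominator, the left-hand side equals $(-1)^n\prod_ke^{i\varphi_{\kappa_k}(\lambda_j-\alpha_k)}$. Hence $Y(\lambda_j)\in\pi(n-1)+2\pi\Z$. The range of $Y$ contains exactly $n$ such numbers, namely the $\pi(2j-n-1)$. The lemma follows because $Y$ is strictly increasing.
\end{proof}

We now integrate $Y$ in two ways. The contour shift in the proof is borrowed from the method of nonlinear integral equations~\cite{KBP,DdV}.

\begin{proof}[Proof of Proposition~\ref{prop:point}]
The integral of $\varphi_\kappa(t-\alpha)$ over $[-T,T]$ tends to $-2\alpha(\pi-2\kappa)$. Grouping conjugate zeros and using~\eqref{eq:sum_zeros}, we get
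\[
\lim_{T\to\infty}\int_{-T}^T(Y+2\theta)\,dt=-\frac{4\pi}3\sum_k\alpha_k=-\frac{2\pi}3\log\frac{g(\pi/4)}{g(\pi/12)} .
\]
Since $H$ is odd, the same limit equals $4\theta\Lambda+I_1+I_2$, where
\[
I_1=\int_{|t|>\Lambda}(Y+2\theta-H)\,dt,\qquad I_2=\int_{-\Lambda}^{\Lambda}(Y-H)\,dt .
\]
By Lemma~\ref{lem:location}, $4\theta\Lambda=\frac{2\pi}9\log n+O(1)$. So it suffices to show that $I_1$ and $I_2$ are bounded.

\emph{The integral $I_1$.} The integrand is $Y(t)-Y(\pm\infty)$. By Lemma~\ref{lem:phase}, $Y$ increases by at most $\pi+2\theta=7\pi/6$ on each of the two half-lines $|t|\ge\Lambda$. Choose $C_0$ with $2\varphi_{\pi/6}(C_0)>7\pi/6$, which is possible because $2\varphi_{\pi/6}(+\infty)=4\pi/3$. For each $k$, the sum~\eqref{eq:Y} contains a term $\varphi_\kappa(t-\alpha_k)$ with $\kappa\le\pi/6$. This term increases by more than $7\pi/6$ on $[\alpha_k-C_0,\alpha_k+C_0]$. It follows that $|\alpha_k|\le\Lambda+C_0$.

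Uniformly in $\kappa$ and in $|t|\ge1$, we have by~\eqref{eq:phi}
\begin{equation}
\label{eq:tail}
c\,e^{-2|t|}\sin2\kappa\le\varphi'_\kappa(t)\le C\,e^{-2|t|}\sin2\kappa .
\end{equation}
So for $t\ge t_0=\Lambda+C_0+1$, the derivative $Y'(t)$ is within constant factors of $Y'(t_0)e^{-2(t-t_0)}$. Its integral is at most $7\pi/6$, whence $Y(+\infty)-Y(t)\le Ce^{-2(t-t_0)}$. The other half-line is treated in the same way, and $|I_1|\le C$.

\emph{The integral $I_2$.} Let
\[
R(t)=ne^{-2|t|}+\sum_ke^{-2|t-\alpha_k|} .
\]
By~\eqref{eq:tail} and $|\varphi_\kappa|\le\pi$, we have $Y(t+1)-Y(t-1)\le CR(t)$. On the other hand, $Y-Z_\infty$ is bounded by Lemmas~\ref{lem:location} and~\ref{lem:phase}, so that $Y(t+1)-Y(t-1)\ge c\,e^{3(\Lambda-|t|)/2}-C$. Therefore
\begin{equation}
\label{eq:R}
R(t)\ge c\,e^{3(\Lambda-|t|)/2}
\end{equation}
for $|t|\le\Lambda-C$. As $\log R$ is $2$-Lipschitz, \eqref{eq:R} holds for all $|t|\le\Lambda$ with a smaller $c$.

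By~\eqref{eq:phi}, the function $A=(-1)^ne^{iY}$ extends holomorphically to the strip $0\le\Im t\le\pi/12$. For real $t$ and $0\le s\le\pi/12$,
\[
\bigl|e^{i\varphi_\kappa(t+is)}\bigr|^2=1-\frac{\sin2\kappa\,\sin2s}{\sinh^2t+\sin^2(\kappa+s)} .
\]
This is at most $1$ for all $\kappa\in(0,\pi/3]$, and at most $\exp(-cse^{-2|t|})$ for $\kappa\in[\pi/6,\pi/3]$. Each real zero, and one zero of each conjugate pair, has $\kappa_k\ge\pi/6$. Hence
\begin{equation}
\label{eq:A}
|A(t+is)|\le e^{-csR(t)} .
\end{equation}

On the real axis, away from the $\lambda_j$, we have $A=e^{i(Y-H)}$ and $|Y-H|<\pi$. Thus $Y-H=2\Im\log(1+A)$ with the principal logarithm. Apply Cauchy's theorem to $\log(1+A)$ on the rectangle $[-\Lambda,\Lambda]\times[s_0,\pi/12]$ and let $s_0\downarrow0$. By bounded convergence, the imaginary part of the integral over the lower side tends to $I_2/2$. On the three other sides we use $|\log(1+A)|\le-\log(1-|A|)$, together with~\eqref{eq:R} and~\eqref{eq:A}. This gives
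\[
|I_2|\le-4\int_0^{\pi/12}\log(1-e^{-cs})\,ds-4\int_0^\infty\log\bigl(1-\exp(-ce^{3t/2})\bigr)\,dt\le C .\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Critical exponents}
\label{sec:exponents}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We are ready to prove Theorem~\ref{theo:main}. Part~\eqref{it:main2} corresponds to $\theta=\pi/2$, which lies on the line carrying the zeros of $g$, and it needs a separate argument.

\subsection{Loops with a nonzero weight}

\begin{proof}[Proof of~\eqref{it:main1} in Theorem~\ref{theo:main}]
By~\eqref{eq:g_product}, the function
\[
E(\theta)=\log\frac{g(\theta)}{g(0)}+\frac{6\theta^2}{\pi^2}\log n,\qquad E(0)=0,
\]
is holomorphic and even in the strip $|\Re\theta|<\pi/2$. By Theorem~\ref{theo:product} we can take $\varepsilon_n(\theta)=E(\theta)-E(\pi/3)$. So we must bound $E$ on compact sets, uniformly in $n$. For $|\Re\theta|<\pi/3$ put
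\[
D(\theta)=E(\theta+\pi/6)-E(\theta-\pi/6),\qquad v=\Re D .
\]
Then $e^{-D}=F$, $D(0)=0$ and $v(-\bar\theta)=-v(\theta)$.

Fix $0<\delta<\pi/24$; constants may now depend on $\delta$. By Proposition~\ref{prop:upper}, $v+C$ is a positive harmonic function in the strip $0<\Re\theta<\pi/3-\delta$. By Proposition~\ref{prop:point}, its value at $\pi/12$ is bounded. This strip has width greater than $\pi/4$. Mapping it to a half-plane by an exponential and applying Harnack's inequality, we obtain
\begin{equation}
\label{eq:harnack}
|v(\theta)|\le Ce^{4|\Im\theta|}
\end{equation}
for $\delta\le\Re\theta\le\pi/3-2\delta$. By symmetry the same holds in the reflected strip. In the remaining strip $|\Re\theta|\le\delta$, the function $v$ is bounded for each fixed $n$. Comparing it with a multiple of the harmonic function $\cos(4\Re\theta)\cosh(4\Im\theta)$, we see that~\eqref{eq:harnack} holds there too.

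The gradient estimate for harmonic functions now bounds $D'$. Integrating from $0$, we get
\[
|D(\theta)|\le Ce^{4|\Im\theta|}\qquad\text{for }|\Re\theta|\le\pi/3-3\delta .
\]

To recover $E$, integrate $9E(\theta+z)/\sin^2(3z)$ along the boundary of the strip $|\Re z|\le\pi/6$. For fixed $n$ the function $E$ grows at most quadratically there, and the only pole is $z=0$. Hence
\[
E'(\theta)=\frac9{2\pi}\int_{-\infty}^{\infty}\frac{D(\theta+it)}{\cosh^2(3t)}\,dt,\qquad|\Re\theta|<\pi/3 .
\]
The kernel decays like $e^{-6|t|}$, and $\delta$ is arbitrary. So $E'$, and therefore $E$, is bounded on compact subsets of $|\Re\theta|<\pi/3$, uniformly in $n$. For $0<\Re\theta<\pi/2$ we use $E(\theta)=E(\theta-\pi/3)+D(\theta-\pi/6)$, and the rest of the strip follows because $E$ is even.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
For $s$ in a small complex disc around $0$, define $\theta(s)$ by $2\cos\theta(s)=e^s$ and $\theta(0)=\pi/3$. We have just shown that, uniformly in this disc,
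\[
\log\E_n[e^{sN}]=\psi(s)\log n+O(1),\qquad\psi(s)=\frac23-\frac{6\,\theta(s)^2}{\pi^2} .
\]
By Cauchy's estimates the $k$th cumulant of $N$ is $\psi^{(k)}(0)\log n+O(1)$ for each $k$. The values $\theta'(0)=-1/\sqrt3$ and $\theta''(0)=-4/(3\sqrt3)$ give the mean and the variance. After standardization the cumulants of order at least $3$ tend to $0$, which proves asymptotic normality. For the last claim, note that $\Prob_n$ is invariant under exchanging the colours, and under the translation by $(n,0)$, which exchanges $x$ and $y$.
\end{proof}

\subsection{Configurations with no surrounding loop}

\begin{proof}[Proof of~\eqref{it:main2} in Theorem~\ref{theo:main}]
Let $n=2\nu$. By~\eqref{eq:g_product}, $g(\theta)=\prod_{k=1}^\nu4(\cos^2\theta+\sinh^2s_k)$. Since $\cos(\pi/6)=\sin\eta$,
\begin{equation}
\label{eq:U}
\log\frac{g(\pi/6)}{g(\pi/2)}=2J(s_1)+U,\qquad\text{where}\quad U=2\sum_{k\ge2}J(s_k).
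\end{equation}

We first bound $U$ from below. For $0<\delta<\pi/3$,
\[
\log\frac{g(\pi/6)}{g(\pi/2-\delta)}=\sum_{k=1}^\nu\log\frac{\sinh^2s_k+\sin^2\eta}{\sinh^2s_k+\sin^2\delta}\le U+C_\delta .
\]
By part~\eqref{it:main1}, the left-hand side is at least $(\frac43-2\delta)\log n-C_\delta$. As $\delta$ is arbitrary, $U\ge(\frac43-o(1))\log n$.

For the upper bound, observe that $J$ is positive and convex on $(0,\infty)$, since there
\[
J(t)=\sum_{l\ge1}\frac{1-\cos2l\eta}{l}\,e^{-2lt} .
\]
Apply Lemma~\ref{lem:location} to the single term $\widehat w_j$ with $\sigma_j=s_1$. By convexity,
\[
J(2s_1)+U\le J(2s_1)+\sum_{k\ge2}\bigl(J(s_k-s_1)+J(s_k+s_1)\bigr)=\log\widehat w_j\le\frac43\log n+C .
\]

The two bounds show that $U=(\frac43+o(1))\log n$ and $J(2s_1)=o(\log n)$. The function $J(t)-J(2t)$ is bounded on $(0,\infty)$, so $J(s_1)=o(\log n)$ as well. Now~\eqref{eq:U}, Theorem~\ref{theo:product} and part~\eqref{it:main1} give
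\[
\Prob_n[N=0]=\frac{g(\pi/6)}{g(\pi/3)}\cdot\frac{g(\pi/2)}{g(\pi/6)}=n^{\frac12}\cdot n^{-\frac43+o(1)}=n^{-\frac56+o(1)} .\qedhere
\]
\end{proof}

\end{document}
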